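\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\by}{\mathbf{y}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rank}
\numberwithin{equation}{section}

\title[The diameter of the symmetric group]{Growth at a single scale and an almost polynomial bound on the diameter of the symmetric group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
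We prove that every connected Cayley graph of the symmetric group $S_n$ or the alternating group $A_n$ has diameter at most $n^{O(\log\log n)}$. This improves the bound $\exp(O(\log^4n\log\log n))$ of Helfgott and Seress, and gives Babai's conjecture for alternating groups up to the factor $\log\log n$ in the exponent. The proof does not use the classification of finite simple groups. It starts from an effective growth theorem: if a generating set $S$ of a non-abelian finite simple group has the least possible Kazhdan constant $\kappa$ in a given representation, then $|S^R|\ge R^{c\log R}$ at every scale $R\le1/\kappa$. As an application, a finitely generated group with infinitely many alternating quotients has balls of size at least $\exp(r^{c/\log\log r})$ at infinitely many radii $r$.
\end{abstract}

\maketitle

\section{Introduction}

\noindent\textsc{Background.} Let $G$ be a group with a finite symmetric generating set $S$ containing the identity. By Gromov's theorem \cite{gromov}, if $|S^r|$ grows polynomially then $G$ is virtually nilpotent. Shalom and Tao \cite{st} and Breuillard, Green and Tao \cite{bgt} showed that it is enough to have $|S^r|\le r^D$ at one sufficiently large radius. Tessera and Tointon \cite{tt} then proved Benjamini's conjecture that such a bound persists, with the same degree $D$, at all larger radii. In the last two results the meaning of `sufficiently large' is ineffective, and in the first the threshold is doubly exponential in a power of $D$. A basic problem in the subject is to find the true threshold, or in other words to decide how slowly a group with no nilpotent structure can grow.

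For finite simple groups this is a question about diameters. Write $\diam(G)$ for the largest diameter of a connected Cayley graph of a finite group $G$. Breuillard and Tointon \cite{bt} deduced from the theory of approximate groups that $\diam(G)\ll_\eps|G|^\eps$ for every non-abelian finite simple group $G$. Babai's conjecture \cite{bs92} predicts that $\diam(G)\le(\log|G|)^{O(1)}$. Eberhard, Maini, Sabatini and Tracey \cite{emst} have recently shown that this would imply Grigorchuk's gap conjecture for residually finite groups.

For the alternating groups Babai's conjecture reads $\diam(A_n)\le n^{O(1)}$. Polynomial bounds are known for generating sets containing an element with many fixed points \cite{bbs,six}. For arbitrary generating sets, Babai and Seress \cite{bs88} obtained $\exp((1+o(1))\sqrt{n\log n})$. To our knowledge the best bound until now is that of Helfgott and Seress \cite{hs},
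\[
\diam(A_n)\le\exp\big(O(\log^4n\log\log n)\big),
\]
whose proof uses the classification of finite simple groups.

\bigskip
\noindent\textsc{Principal new results.} Our main theorem is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that $\diam(A_n)$ and $\diam(S_n)$ are at most $n^{C\log\log n}$ for every $n\ge3$.
\end{theorem}

\begin{remark*}
We do not obtain the conjectured polynomial bound. Each of the three stages of the proof loses a factor $\log\log n$ in the exponent. The constant $C$ is effective, and the classification is not used.
\end{remark*}

Theorem \ref{thm:main} comes from a spectral estimate. Call a generating set \emph{lean} if it has the form $\{1\}\cup S_0\cup S_0^{-1}$, where $S_0$ is minimal under inclusion among generating sets. Given a lean set $S$, write $L=1-\E_{s\in S}\,s$ for its Laplacian. Let $\Omega_k$ be the set of $k$-tuples of distinct elements of $[n]=\{1,\ldots,n\}$. If $S$ generates $A_n$, let $\gamma_k$ be the least eigenvalue of $L$ on the space $L^2_0(\Omega_k)$ of real functions of mean zero on $\Omega_k$.

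\begin{theorem}\label{thm:gap}
Let $n$ be large and let $k=\lceil2n/5\rceil$. Then $\gamma_k\ge n^{-O(\log\log n)}$ for every lean generating set of $A_n$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We may assume that $n$ is large. By Schreier's lemma it suffices to treat a lean generating set $S$ of $A_n$. The Schreier graph on $\Omega_k$ has diameter $O(\gamma_k^{-1}\log|\Omega_k|)$, so $S^D$ is transitive on $\Omega_k$ for some $D=n^{O(\log\log n)}$. The stabiliser of a $k$-tuple is a copy of $A_{n-k}$, and by Schreier's lemma it is generated by elements of $S^{2D+1}$. Applying Theorem \ref{thm:gap} to this group as well, we find $g\ne1$ of length $n^{O(\log\log n)}$ that moves at most $\frac9{25}n+1\le k$ points.

Some $x\in S^D$ maps the support of $g$ to a set meeting that support in exactly one point. The commutator of $g$ and $xgx^{-1}$ is then a $3$-cycle. Its conjugates by $S^D$ include all $3$-cycles, and every element of $A_n$ is a product of at most $n$ of these.
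\end{proof}

The proof of Theorem \ref{thm:gap} needs a single-scale growth theorem in which the degree can be as large as the logarithm of the radius. It turns out that we need this only for the worst generating set, for which there is a short proof. Suppose that a finite group $G$ acts orthogonally on a finite-dimensional real Hilbert space $\cH\ne0$ with no non-zero fixed vector, and set
\begin{equation}\label{eq:kappa}
\kappa(G,\cH)=\min_{\langle S\rangle=G}\ \min_{\|f\|=1}\ \max_{s\in S}\|sf-f\|.
\end{equation}
This is positive, and the outer minimum is attained by some lean set. We call any such lean set \emph{extremal}.

\begin{theorem}\label{thm:growth}
There is an absolute constant $c>0$ with the following property. If $G$ is a non-abelian finite simple group, $\cH$ is as above and $S$ is extremal, then $|S^R|\ge\exp(c\log^2R)$ whenever $1\le R\le1/\kappa(G,\cH)$.
\end{theorem}

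\bigskip
\noindent\textsc{Overview of the argument.} We prove Theorem \ref{thm:growth} in Section \ref{sec:extremal}. Slow growth confines the orbit of an almost invariant vector, locally, to a space of small dimension. This principle is due to Kleiner \cite{kleiner}, and our use of covariance operators follows Ozawa \cite{ozawa} and Erschler and Ozawa \cite{eo}. We bound the dimension by a Gaussian variant of the Alexandrov--Bakelman--Pucci argument. Commutator shrinking, as in the Bieberbach--Frobenius proof of Jordan's theorem, then gives a generating set that contradicts extremality.

We then bound $\gamma_k$ in three ranges of $k$. Section \ref{sec:short} treats $k\ll\log n$. There we show that an abrupt drop in $\gamma_k$ forces a large ball to have size at most $n^{O(\log n)}$, which Theorem \ref{thm:growth} rules out.

For larger $k$ we use the action of $S_k$ on the positions of a tuple. Its role is analogous to that of the setwise stabiliser in the work of Wielandt \cite{wielandt}, Pyber \cite{pyber} and Helfgott and Seress \cite{hs}. The multiplicity argument of Sarnak and Xue \cite{sx} disposes of the representations of $S_k$ of large degree. The others have large positive character values on odd cycles, as we show in Section \ref{sec:characters}. We exploit this with $3$-cycles in Section \ref{sec:middle}, to reach $k=\log^{20}n$, and with cycles of length about $2\log n$ in Section \ref{sec:long}, to reach $k=2n/5$.

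\bigskip
\noindent\textsc{An application to growth.} Grigorchuk's gap conjecture predicts a stretched-exponential lower bound for the growth of every group that is not virtually nilpotent. Theorem \ref{thm:main} comes close to this for groups with large alternating quotients.

\begin{corollary}
There is an absolute constant $c>0$ with the following property. Let $G$ be a group with a finite symmetric generating set $S\ni1$, and suppose that $G$ maps onto $A_n$ for infinitely many $n$. Then $|S^r|\ge\exp(r^{c/\log\log r})$ for infinitely many $r$.
\end{corollary}
\begin{proof}
If $G$ maps onto $A_n$, with $n$ large, and $r=\lceil n^{C\log\log n}\rceil$, then $|S^r|\ge n!/2\ge e^n$ and $n\ge r^{1/(2C\log\log r)}$.
\end{proof}

\bigskip
\noindent\textsc{Notation.} The constants implied by $O(\cdot)$, $\ll$ and $\gg$ are absolute unless a subscript indicates otherwise, and from now on $n$ exceeds a suitable absolute constant. Finite sets carry the uniform probability measure. We write $S^r=S^{\lfloor r\rfloor}$ for real $r$, and $|g|$ for word length.

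We use the following observation of Milnor \cite{milnor}: if $g_i\notin\langle g_1,\ldots,g_{i-1}\rangle$ for each $i\le m$, then the $2^m$ products $g_1^{\eps_1}\cdots g_m^{\eps_m}$ with $\eps_i\in\{0,1\}$ are distinct. In particular, a lean generating set of $A_n$ has at most $n^2$ elements.

Given a lean set $S$, let $X_t$ be the continuous-time random walk with law $e^{-tL}$. For a vector $f$ in an orthogonal representation, set
\[
\cE(f)=\langle Lf,f\rangle=\tfrac12\E_{s\in S}\|sf-f\|^2,
\]
so that $\E\|X_tf-f\|^2\le2t\cE(f)$. The gap $\gamma_k$ is non-increasing in $k$. The $A_n$-orbits on $[n]^k$ are copies of sets $\Omega_i$ with $i\le k$, so a function $\psi$ on $[n]^k$ with $A_n$-average $\bar\psi$ satisfies
\begin{equation}\label{eq:poincare}
\|\psi-\bar\psi\|^2\le\cE(\psi)/\gamma_k.
\end{equation}

\section{Growth of extremal generating sets}\label{sec:extremal}

In this section we prove Theorem \ref{thm:growth}. Fix $G$, $\cH$ and $S$ as in its statement, and write $\kappa=\kappa(G,\cH)$ and $V(r)=\log|S^r|$. Let $f\in\cH$ be a unit eigenvector for the least eigenvalue $\lambda$ of $L$, so that $\lambda\le\kappa^2/2$. Set $b(g)=(gf-f)/\kappa$. Then
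\[
b(gh)=b(g)+gb(h)\qquad\text{and}\qquad\E_{s\in S}\|b(s)\|^2\le1.
\]
In the next two lemmas $r$ is a real number, larger than a suitable absolute constant, such that
\begin{equation}\label{eq:standing}
|S|\le r,\qquad V:=V(r^{200})\le r,\qquad\kappa\le r^{-200}.
\end{equation}
In particular $\|b(s)\|\le r$ for $s\in S$. Let $t=r^{46}$, let $Y$ be the position of the walk at an independent exponential time of mean $t$, and let $s\in S$ be uniform and independent of $Y$. Define the positive semidefinite operators
\[
Q_0=\E\,b(s)\otimes b(s),\qquad Q=\E\,YQ_0Y^{-1}.
\]
They have the same trace, which is at most $1$, and they satisfy the resolvent equation
\begin{equation}\label{eq:resolvent}
Q_0-Q=t\,(Q-\E\,sQs^{-1}).
\end{equation}

\begin{lemma}\label{lem:det}
We have $\log\det(1+r^{24}Q)\ll V$.
\end{lemma}
\begin{proof}
Let $\eta=r^{-90}$, let $p$ be a standard Gaussian vector in $\cH$, and consider the random function
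\[
F(x)=\langle p,b(x)\rangle-\eta\|b(x)\|^2-\eta|x|
\]
on $G$. Write $\pi(x)$ for the probability that $F$ attains its maximum at $x$. Since $F(1)=0$, the Gaussian tail bound gives
\begin{equation}\label{eq:far}
\pi(x)\le\Prob(F(x)\ge0)\le e^{-2\eta^2|x|}.
\end{equation}

We next bound $\pi(x)$ uniformly in $x$. For $q\in\cH$ and $a\ge1$ write $\|q\|_{(a)}=(\E|\langle q,Yb(s)\rangle|^a)^{1/a}$. Suppose that $x$ maximises $F$ and that $|\langle p,xf\rangle|\le r$. Put $q=x^{-1}(p-2\eta b(x))$ and $u(y)=\langle q,b(y)\rangle$. The inequality $F(xy)\le F(x)$ gives
\[
u(y)\le\eta(\|b(y)\|^2+|y|)\qquad(y\in G).
\]
Let $Y'$ be either $Y$ or $Ys$. Then $\E\,Y'f=(1-a)f$ with $0\le a\le(t+1)\lambda$. Hence $\E\|b(Y')\|^2\le t+1$, and also $\E|Y'|\le t+1$, so that $\E\,u(Y')_+\le4\eta t$. Moreover
\[
|\E\,u(Y')|\le t\kappa|\langle q,f\rangle|\le t\kappa(r+4\eta/\kappa)\le5\eta t.
\]
Thus $\E|u(Y')|\le13\eta t$. Since $\langle q,Yb(s)\rangle=u(Ys)-u(Y)$, we obtain $\|q\|_{(1)}\le26\eta t$.

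For fixed $x$, the vector $q$ is a translate of a standard Gaussian vector. By Anderson's inequality, translating a symmetric convex set does not increase its Gaussian measure, so
\[
\pi(x)\le\Prob(\|p\|_{(1)}\le26\eta t)+2e^{-r^2/2}.
\]
The function $p\mapsto\|p\|_{(4)}$ is $r$-Lipschitz with mean at most $2r$. By Gaussian concentration it exceeds $r^2$ with probability at most $e^{-r^2/4}$. If $\|p\|_{(1)}\le26\eta t$ and $\|p\|_{(4)}\le r^2$, then H\"older's inequality gives
\[
\langle Qp,p\rangle=\|p\|_{(2)}^2\le\|p\|_{(1)}^{2/3}\|p\|_{(4)}^{4/3}\le r^{-24}.
\]
Since $\E\exp(-\frac12r^{24}\langle Qp,p\rangle)=\det(1+r^{24}Q)^{-1/2}$, we conclude that
\[
\pi(x)\le\pi_0:=2\det(1+r^{24}Q)^{-1/2}+3e^{-r^2/4}.
\]
Combining this with \eqref{eq:far} and the submultiplicativity of the sizes of balls, we have
\[
1\le\sum_x\pi(x)\le\pi_0^{1/2}\sum_xe^{-\eta^2|x|}\le\pi_0^{1/2}\sum_{i\ge0}e^{(i+1)V-i\eta^2\lfloor r^{200}\rfloor}\le2\pi_0^{1/2}e^V.
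\]
The lemma follows, since $\log2\le V\le r$.
\end{proof}

\begin{lemma}\label{lem:projection}
There is an orthogonal projection $P$ of rank $O(V/\log r)$ such that
\[
\|Pg-gP\|\le r^{-4}\qquad\text{and}\qquad\|(1-P)b(g)\|\le r^{-4}\qquad(g\in S^{r^2}).
\]
\end{lemma}
\begin{proof}
Let $\tau=r^{-23}$. By Lemma \ref{lem:det}, the number of eigenvalues of $Q$ that are at least $\tau$ is $O(V/\log r)$, and the sum of those that are at most $2\tau$ is $O(\tau V)$. In particular, $[\tau,2\tau]$ contains an interval of length $\gg\tau/r$ free of eigenvalues. Let $P$ be the spectral projection of $Q$ for the eigenvalues above this interval.

If $P'$ is an orthogonal projection of the same rank, then $\tr P(1-P')$ and $\tr(1-P)P'$ both equal $\frac12\|P-P'\|_{\rm HS}^2$, and therefore
\[
\tr PQ-\tr P'Q\gg(\tau/r)\|P-P'\|_{\rm HS}^2.
\]
Taking $P'=s^{-1}Ps$ and using \eqref{eq:resolvent}, we obtain
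\[
1\ge\tr P(Q_0-Q)\gg(t\tau/r)\,\E\|Ps-sP\|_{\rm HS}^2.
\]
As $|S|\le r$, this shows that $\|Ps-sP\|\le r^{-10}$ for every $s\in S$. It also shows that $\tr PQ_0\ge\tr PQ$, and hence that
\[
\E\|(1-P)b(s)\|^2=\tr(1-P)Q_0\le\tr(1-P)Q\ll\tau r.
\]
Thus $\|(1-P)b(s)\|\le r^{-10}$ for every $s\in S$. For $g\in S^{r^2}$, telescoping now gives $\|Pg-gP\|\le r^{-8}$, and the cocycle identity gives $\|(1-P)b(g)\|\le r^2(r^{-10}+r^{-7})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
Write $\ell=\log^2R$. We may assume that $R$ is large and that $V(R)\le\ell/10$. By Milnor's observation this implies $|S|\le\ell$, so \eqref{eq:standing} holds whenever $\ell\le r\le R^{1/200}$. Fix such an $r$, and let $P$ be given by Lemma \ref{lem:projection}.

We first note that if $1\ne g\in S^{r^2}$, then the elements $x^{-1}gx$ with $x\in S^r$ generate $G$. Indeed, let $H_i=\langle x^{-1}gx:x\in S^i\rangle$. If $H_i=H_{i+1}$ then $H_i$ is normal, and hence equal to $G$. So if $H_{\lfloor r\rfloor}\ne G$, Milnor's observation gives $2^{\lfloor r\rfloor}$ distinct elements of $S^{r^4}$, contrary to $V(R)\le r/10$.

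We claim that
\begin{equation}\label{eq:pigeon}
V(r)\le(\rank P)^2\log201.
\end{equation}
Suppose not. Write $\theta(g)=\|(g-1)P\|$, $\beta(g)=\|b(g)\|$ and $\delta=r^{-4}$. The operators $PgP$ lie in the unit ball of a normed space of dimension $(\rank P)^2$. By volume comparison there are distinct $g,g'\in S^r$ with $\|P(g-g')P\|\le1/100$. The element $g_0=g^{-1}g'\ne1$ then satisfies $\theta(g_0)\le1/50$ and $\beta(g_0)\le2r^2$.

For every $v\in\cH$ we have $\|(g-1)v\|\le\theta(g)\|v\|+2\|(1-P)v\|$. For $x\in S^r$, this and the identity $xb(x^{-1}gx)=b(g)+(g-1)b(x)$ give
\begin{equation}\label{eq:conj}
\theta(x^{-1}gx)\le\theta(g)+2\delta,\qquad\beta(x^{-1}gx)\le\beta(g)+r^2\theta(g)+2\delta.
\end{equation}
Write $[g,h]=g^{-1}h^{-1}gh$. For $g,h\in S^{r^2}$, the identity $gh-hg=(g-1)(h-1)-(h-1)(g-1)$ similarly gives
\begin{equation}\label{eq:comm}
\theta([g,h])\le2\theta(g)\theta(h)+4\delta,\qquad\beta([g,h])\le\theta(g)\beta(h)+\theta(h)\beta(g)+4\delta.
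\end{equation}

As $G$ has trivial centre, we can choose $x_i\in S^r$ successively so that $g_{i+1}=[g_i,x_i^{-1}g_ix_i]\ne1$. We do this $O(\log\log r)$ times. Since $|g_i|\ll4^ir$, all the elements involved lie in $S^{r^2}$. By \eqref{eq:conj}, \eqref{eq:comm} and induction,
\[
\theta(g_{i+1})\le2\theta(g_i)^2+5\delta,\qquad\beta(g_{i+1})\le9r^2(\theta(g_i)+\delta)\le2r^2.
\]
After $O(\log\log r)$ steps we therefore reach an element $g\ne1$ with $\theta(g)\ll\delta$ and $\beta(g)\ll r^2\delta$. Its conjugates by $S^r$ generate $G$, and by \eqref{eq:conj} each of them moves $f$ by $O(r^{-2}\kappa)<\kappa$. This contradicts \eqref{eq:kappa}, and proves \eqref{eq:pigeon}.

Set $w(r)=V(r)/\log^2r$. By \eqref{eq:pigeon} and the bound on $\rank P$, we have $w(r^{200})\ge c_1w(r)^{1/2}$ for an absolute constant $c_1\in(0,1)$. Let $i=\lfloor\log\log R/(2\log200)\rfloor$, and iterate this inequality starting from $r=R^{200^{-i}}\ge\exp(\sqrt{\log R})\ge\ell$. Since $w(r)\ge1/(2\ell)$ and $2^i\gg(\log R)^{1/20}$, we obtain
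\[
w(R)\ge c_1^2(2\ell)^{-2^{-i}}\ge c_1^2/2.\qedhere
\]
\end{proof}

\section{Tuples of logarithmic length}\label{sec:short}

Our aim here is the first stage of the proof of Theorem \ref{thm:gap}.

\begin{prop}\label{prop:short}
For $k=\lceil4000\log n\rceil$ and every lean generating set of $A_n$, we have $\gamma_k\ge n^{-O(\log\log n)}$.
\end{prop}

We deduce it from Theorem \ref{thm:growth} and the following bound on approximate stabilisers.

\begin{prop}\label{prop:stabiliser}
There is an absolute integer $C$ with the following property. Let $S$ be a lean generating set of $A_n$, let $C\le k\le\log^2n$, and let $d=\min\{k,\lfloor\frac1{300}\log n\rfloor\}$. Suppose that $f\in L^2_0(\Omega_{k+d})$ is a unit vector with $\cE(f)\le n^{-C}\gamma_k$. Then
\[
|\{g\in A_n:\|gf-f\|\le n^{-C}\}|\le n^{C(k+\log n)}.
\]
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:short} from Proposition \ref{prop:stabiliser}]
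Write $\kappa_k=\kappa(A_n,L^2_0(\Omega_k))$. Every lean generating set satisfies $\gamma_k\ge\kappa_k^2/(2n^2)$. Let $C\le k\le4000\log n$ and let $d$ be as above. We claim that $\kappa_{k+d}\ge n^{-B}\kappa_k$ for a large absolute constant $B$.

If not, choose an extremal set $S$ and a unit vector $f$ attaining $\kappa_{k+d}$. Then $\cE(f)\le n^{2-2B}\gamma_k$. If $R=n^{B-C-1}$, every element of $S^R$ moves $f$ by at most $n^{-C}$. Theorem \ref{thm:growth} and Proposition \ref{prop:stabiliser} give
\[
c(B-C-1)^2\log^2n\le\log|S^R|\le4001\,C\log^2n,
\]
which is false for large $B$. This proves the claim.

Every Schreier graph on $\Omega_C$ is connected, so $\kappa_C\ge|\Omega_C|^{-3/2}\ge n^{-O(1)}$. The proposition follows from $O(\log\log n)$ applications of the claim.
\end{proof}

To prove Proposition \ref{prop:stabiliser} we use $f$ to attach an $n\times n$ matrix to each tuple, almost equivariantly. We then show that $O(k+\log n)$ points supply enough matrices to leave no symmetry. The first lemma will also be used in Section \ref{sec:middle}.

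\begin{lemma}\label{lem:marginals}
Let $f\in L^2_0(\Omega_l)$ be a unit vector. There is a non-negative unit vector $h\in L^2(\Omega_l)$, vanishing on at least half of $\Omega_l$, such that the functions $h_J=\E[h^2\mid\bx_J]^{1/2}$ satisfy
\[
\|gh_J-h_J\|\le\sqrt2\|gf-f\|\qquad(J\subset[l],\ g\in A_n).
\]
\end{lemma}
\begin{proof}
If $M$ is a median of $f$, then one of $(f-M)_+$ and $(M-f)_+$ has norm at least $1/\sqrt2$. Let $h$ be its normalisation. The map $h\mapsto h_J$ is equivariant, and it is $1$-Lipschitz by the triangle inequality.
\end{proof}

For the rest of this section we assume the hypotheses of Proposition \ref{prop:stabiliser}, with $C$ sufficiently large. We write elements of $\Omega_{m+2}$ as $(\Sigma,x,z)$ with $\Sigma\in\Omega_m$, and we write $\E_x$ or $\E_z$ for the average over one coordinate with the others fixed.

\begin{lemma}\label{lem:matrix}
There exist $m\le2k$ and $u:\Omega_{m+2}\to\R$ such that $\E_zu^2\le9$ everywhere, such that
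\[
\|u\|\ge100^{-d-2},\qquad\|\E_xu\|\le\tfrac12\|u\|,\qquad\|\E_zu\|\le\tfrac12\|u\|,
\]
and such that $\|gu-u\|\ll\sqrt n\|gf-f\|$ for all $g\in A_n$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:marginals} and set $\eps_J=\|h_J-1\|$, so that $\eps_{[k+d]}\ge1/2$. Among the sets $J$ with $|J|\ge k$, choose one maximising $100^{-|J|}\eps_J$. Then $\eps:=\eps_J\ge100^{-d}/2$. If $|J|$ were equal to $k$, we would have $\eps^2\le2\operatorname{Var}h_J\le4n^{-C}$. Hence $|J|>k$, and $\eps_{J'}\le\eps/100$ whenever $J'$ is obtained by deleting one element of $J$.

Write the coordinates indexed by $J$ as $(\Sigma,x,z)$. Let $h'$ and $h''$ be the functions $h_{J'}$ obtained by deleting $z$ and $x$, respectively, and set
\[
H=h_J/\max\{1,h',h''\}.
\]
Then $\E_xH^2\le1$ and $\E_zH^2\le1$ everywhere. In particular $H\le\sqrt n$, from which $\|gH-H\|\ll\sqrt n\|gf-f\|$ follows. We also have
\[
\|H-h_J\|^2\le\|h'-1\|^2+\|h''-1\|^2\le2(\eps/100)^2.
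\]

If $\|(H-2)_+\|\ge\eps/100$, take $u=(H-2)_+$. This function is non-zero on at most a quarter of each row and column, so the bounds on $\E_xu$ and $\E_zu$ follow from the Cauchy--Schwarz inequality.

Otherwise $H_1=\min\{H,2\}$ satisfies $\|H_1-h_J\|\le\eps/40$, and we take $u=H_1^2-1$. Then $|u|\le3$ and $\|u\|\ge\|H_1-1\|\ge\eps/2$. Since $\E_zH_1^2\le1$, we have
\[
\|\E_zu\|\le2\|(\E_zH_1^2)^{1/2}-1\|\le2(\eps/40+\eps/100)\le\eps/4,
\]
and the same holds for $\E_xu$.
\end{proof}

Extend $u$ by zero to $[n]^{m+2}$, and define
\[
\alpha=\tfrac12\,\E\big(u(\Sigma,x,z)-u(\Sigma,y,z)-u(\Sigma,x,z')+u(\Sigma,y,z')\big)^2,
\]
where $(\Sigma,x,y,z,z')$ is uniform in $\Omega_{m+4}$. Expanding the square, and allowing for the $O(1/n)$ chance of a coincidence between independent points, we find that
\[
\alpha\ge2\big(\|u\|^2-\|\E_xu\|^2-\|\E_zu\|^2\big)-O(\|u\|^2/n)\ge\tfrac12\|u\|^2.
\]
Thus $10^{-5d}\le\alpha\ll1$. Set $T=10^{11d}$, so that $T\alpha^2\ge10^d$ and $T\le n^{1/10}$.

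Two random $m$-subsets of $[N]$ share more than $k/2$ elements with probability at most $2^m(m/N)^{k/2}$. We may therefore fix $N=O(k)$ and $m$-subsets $J_1,\ldots,J_T\subset[N]$ whose pairwise intersections have size at most $k/2$. A \emph{batch} is a uniformly random $B\in[n]^N$, and its \emph{tuples} are the restrictions $\Sigma_i=B|_{J_i}\in[n]^m$.

Let $\tilde u$ be any function on $[n]^{m+2}$ with $|\tilde u-u|\le n^{-30}$ everywhere. For $w:[n]\to\R$ and $\Sigma\in[n]^m$, set
\[
w_\Sigma(x)=n^{-1/2}\sum_z\tilde u(\Sigma,x,z)w(z).
\]
We call $w$ \emph{standard} if $\E w=0$ and $\E w^2=1$.

\begin{lemma}\label{lem:batch}
Let $w$ be standard, let $K=\E w^4$, and for a batch $B$ set
\[
\rho(x,y)=\frac1T\sum_{i=1}^T\big(w_{\Sigma_i}(x)-w_{\Sigma_i}(y)\big)^2.
\]
Then $\E_B(\rho(x,y)-\alpha)^2\ll K/T$ whenever $x\ne y$, and $\E_B\E_{x,y}\,\rho(x,y)\ge\alpha/2$.
\end{lemma}
\begin{proof}
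Fix $x\ne y$, let $\Sigma\in[n]^m$ be uniform, and put $D=w_\Sigma(x)-w_\Sigma(y)$. We claim that if $I\subset[m]$ has at most $k/2$ elements, then
\begin{equation}\label{eq:moments}
\big\|\E[D^2\mid\Sigma_I]-\alpha\big\|\ll\frac{m^2(1+|w(x)|+|w(y)|)}{\sqrt n},\qquad\E D^4\ll K.
\end{equation}
The lemma follows from this. Indeed, two tuples of a batch are independent given their common coordinates, and $w(x)^2\le\sqrt{nK}$. So in the expansion of $\E_B(\rho-\alpha)^2$ the off-diagonal terms contribute $O(m^4Kn^{-1/2})=O(K/T)$, and the diagonal terms contribute $O(K/T)$. The second assertion is the case $I=\varnothing$, averaged over $x$ and $y$.

In proving \eqref{eq:moments} we may replace $\tilde u$ by $u$, with an error of $O(n^{-10})$. With the same error we may then replace $u$ by $gu$, where $g\in A_n$ is uniform and the expectations include an average over $g$. To see this, consider a function of the form
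\[
(\Sigma_I,x_1,z_1,\ldots,x_l,z_l)\mapsto\E\Big[\prod_{i=1}^lu(\Sigma,x_i,z_i)\Bigm|\Sigma_I\Big]\qquad(l\le4).
\]
It has at most $k$ arguments, and its energy is at most $n^{O(1)}\cE(f)$. By \eqref{eq:poincare} it is within $n^{O(1)-C/2}$ of its $A_n$-average in $L^2$. Fixing the $x_i$ and $z_i$, and summing against the values of $w$, costs only a further factor $n^{O(1)}$.

After these replacements, $w_\Sigma(x)=\sum_za_zw(z)$, where $a_x=0$, $\sum a_z^2\le9$, and the law of $(a_z)$ is invariant under even permutations fixing $x$. Centring first $w$ and then $(a_z)$ on $[n]\setminus\{x\}$ changes the sum by $O(1)$. Expand its fourth moment according to the pattern of coincidences among the four indices. The pattern with all indices equal contributes $O(n^{-1}\sum w^4)=O(K)$. Since both sequences now sum to zero, each other pattern contributes $O(n^{-2}(\sum w^2)^2)=O(1)$. This proves the second bound in \eqref{eq:moments}.

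For the first bound, fix $\Sigma$ and average over $g$ only. Let $Z$ be the set consisting of $x$, $y$ and the entries of $\Sigma$, and let $\omega=n^{-1/2}\sum_{z\in Z}|w(z)|\le\sqrt{m+2}$. Write $D=\sum_za'_zw(z)$, so that $\E_g(a'_z)^2\ll1/n$ for all $z$. If $(\Sigma,x,y)$ has no repeated entry, then for distinct $z,z'\notin Z$ the moments $\E_g(a'_z)^2$ and $\E_ga'_za'_{z'}$ do not depend on $z,z'$, and their difference is $\alpha/n$. Since $\sum w=0$ and $\sum w^2=n$, it follows that
\[
\E_gD^2=\alpha+O(\omega+\omega^2).
\]
A repeated entry occurs with probability $O(m^2/n)$, and in that case the same computation gives $\E_gD^2\ll1+\omega^2\ll m$. Finally, $\E_\Sigma\,\omega^2\ll(m^2+w(x)^2+w(y)^2)/n$. Hence $\|\E_gD^2-\alpha\|$ satisfies the first bound in \eqref{eq:moments}, and taking the conditional expectation given $\Sigma_I$ does not increase this norm.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:stabiliser}]
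Choose $\xi\in[0,1)$ uniformly, and set $\tilde u=n^{-30}\lfloor n^{30}u+\xi\rfloor$. We select batches in two stages.

In the first stage we construct a standard function with bounded fourth moment. Begin with the standard multiple of $1_{\{1\}}-1_{\{2\}}$, whose fourth moment is $n/2$. Given a standard function $w$ with $\E w^4=K$, take a new batch and independent random signs, and set
\[
w'=T^{-1/2}\sum_{i=1}^T\pm w_{\Sigma_i},\qquad M_l=\E_{x,y}(w'(x)-w'(y))^l.
\]
By Lemma \ref{lem:batch} we have $\E M_2\ge\alpha/2$ and $\E M_4\le3\,\E\rho^2\le\alpha^2K'$ for some $K'\ll1+10^{-d}K$. Hence
\[
\E\big[M_2-\tfrac14(M_4/K')^{1/2}\big]\ge\alpha/4.
\]
Since $M_2\ll nT$ always, the event $M_4<16K'M_2^2$ has probability at least $n^{-2}$. Condition the batch and the signs on this event, and replace $w$ by the standard function obtained by centring and rescaling $w'$. Its fourth moment is at most $64K'\le O(1)+2^{-d}K$. After $O(d^{-1}\log n)$ repetitions we have $\E w^4\ll1$.

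In the second stage we keep this $w$ and take $\lceil3d^{-1}\log_2n\rceil$ further independent batches. For each pair $x\ne y$, Lemma \ref{lem:batch} and Chebyshev's inequality show that a given batch has $\rho(x,y)=0$ with probability at most $2^{-d}$. So with probability at least $1-1/n$, the functions $w_\Sigma$ from this stage separate the points of $[n]$.

Let $\Lambda$ consist of $1$, $2$ and the entries of all the batches, so that $|\Lambda|\ll kd^{-1}\log n\ll k+\log n$. Let $\mathcal S$ be the family of all their tuples, so that $|\mathcal S|\le n$. A permutation that fixes $\Lambda$ pointwise and preserves the matrices $\tilde u(\Sigma,\cdot,\cdot)$ for $\Sigma\in\mathcal S$ preserves every function constructed above. When the points are separated, such a permutation is the identity.

Call $g\in A_n$ \emph{good} if $\tilde u(g\Sigma,gx,gz)=\tilde u(\Sigma,x,z)$ for all $\Sigma\in\mathcal S$ and $x,z\in[n]$. By the previous paragraph, when the points are separated any two good elements that agree on $\Lambda$ are equal. For each $\Sigma\in\mathcal S$, the law of $(\xi,\Sigma)$ has density at most $n^2$ with respect to the uniform measure. A given $g$ therefore fails to be good with probability at most
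\[
n\cdot n^2\cdot n^2\cdot n^{30}\|gu-u\|,
\]
which is at most $1/10$ if $\|gf-f\|\le n^{-C}$. For some outcome, then, the points are separated and at least half of these elements $g$ are good. Their number is thus at most $2n^{|\Lambda|}$.
\end{proof}

\section{Characters of odd cycles}\label{sec:characters}

The remaining two stages both rest on the following estimate.

\begin{lemma}\label{lem:cycles}
There is an absolute constant $C$ such that the following holds for all large $d$. Let $\chi$ be an irreducible character of $S_d$, and let $c_l$ denote an $l$-cycle. Then $\chi(c_3)\ge-\chi(1)/(d-2)$. If moreover $\chi(1)\le q^d$ with $1\le q\le d^{1/10}$, and $s$ is an even integer with $2\le s\le d^{1/10}$, then
\[
\chi(c_{s+1})\ge(Cq)^{-2s}\chi(1).
\]
\end{lemma}
\begin{proof}
Work in the corresponding representation, and let $\|\cdot\|_p$ be the Schatten norms for the normalised trace. For $A\subset[d-1]$ let $Y_A$ be the average of the transpositions $(i\,d)$ with $i\in A$, and let $Y=Y_{[d-1]}$. Then
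\[
\|Y\|_2^2=\frac1{d-1}+\frac{d-2}{d-1}\cdot\frac{\chi(c_3)}{\chi(1)},
\]
which proves the first assertion.

The sum of the squares of the Jucys--Murphy elements is $\binom d2$ plus the sum of all $3$-cycles. The eigenvalues of these elements are the contents $j-i$ of the boxes $(i,j)$ of the Young diagram of $\chi$ (see \cite{ov}). This gives the classical formula
\[
\frac{\chi(c_3)}{\chi(1)}=\frac{3\sum_{(i,j)}(j-i)^2-3\binom d2}{d(d-1)(d-2)}.
\]
If the longest row or column has length $l$, the hook formula gives $\chi(1)\ge d!/(2l)^d$, so $l\ge d/(2eq)$. The sum of the squared contents is $\gg l^3$, and therefore
\[
\|Y\|_s\ge\|Y\|_2\gg q^{-3/2}\ge d^{-3/20}.
\]

Let $a=\lfloor(d-1)/s\rfloor$. By conjugation, $\eps=\|Y_A-Y\|_s$ is the same for all $A$ of size $a$. The expectation of a convex function of a sample mean does not decrease if we sample with replacement instead of without (\cite[Theorem 4]{hoeffding63}, whose proof applies unchanged to vector-valued samples). Hence
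\[
\eps^s\le\E\Big\|\frac1a\sum_{i=1}^aW_i\Big\|_s^s,
\]
where the $W_i$ are independent self-adjoint operators with mean zero and norm at most $2$. On expanding the $s$th power, only sequences of indices with at most $s/2$ distinct values contribute, and there are at most $a^{s/2}(s/2)^s$ of these. Thus $\eps\le s/\sqrt a$, and so $s\eps\ll d^{-1/4}=o(\|Y\|_s)$.

If $A_1,\ldots,A_s\subset[d-1]$ are disjoint sets of size $a$, then $Y_{A_1}\cdots Y_{A_s}$ is an average of $(s+1)$-cycles. The normalised trace of $Y^s$ is $\|Y\|_s^s$, so H\"older's inequality gives
\[
\frac{\chi(c_{s+1})}{\chi(1)}\ge\|Y\|_s^s-\big((\|Y\|_s+\eps)^s-\|Y\|_s^s\big)\ge\tfrac12\|Y\|_s^s.\qedhere
\]
\end{proof}

We apply this lemma to the action $\bx\mapsto\bx\tau$ of $S_d$ on the positions of a tuple $\bx\in\Omega_d$, which commutes with the action of $A_n$.

\section{Tuples of polylogarithmic length}\label{sec:middle}

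Fix a lean generating set of $A_n$. The second stage of the proof of Theorem \ref{thm:gap} is as follows.

\begin{prop}\label{prop:middle}
If $4000\log n\le k\le\log^{20}n$, then $\gamma_{2k}\ge n^{-O(1)}\gamma_k$.
\end{prop}

Fix such a $k$, and set $j=\lfloor k\log k/(20\log n)\rfloor$. Say that $\Omega_d$ is \emph{mixed at time $t$} if the total variation distance from $X_t\bx$ to the uniform distribution, averaged over $\bx\in\Omega_d$, is at most $1/10$. This property is preserved when $t$ increases or $d$ decreases.

\begin{lemma}\label{lem:not.mixed}
Let $k\le d\le3k$, let $\Phi$ be a map from $\Omega_d$ to the unit ball of a Hilbert space, and suppose that
\[
\sigma:=\E_{(\Sigma,x,y)\in\Omega_{d+1}}\|\Phi(\Sigma,x)-\Phi(\Sigma,y)\|^2>0.
\]
Let $v$ be an integer with $20\log(k/\sigma)\le v\le k$. If $t\ge1/\gamma_k$ and $\cE(\Phi)\le\sigma^2/(k^5t)$, then $\Omega_{d+v-j}$ is not mixed at time $t$.
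\end{lemma}
\begin{proof}
Put $l=d+v$ and $\psi(\Sigma,x,y)=\|\Phi(\Sigma,x)-\Phi(\Sigma,y)\|^2$, so that $0\le\psi\le4$ and $\cE(\psi)\ll\cE(\Phi)$. For $(B,x,y)\in\Omega_{l-1}$, let $U(B,x,y)$ be the average of $\psi(\Sigma,x,y)$ over all $(d-1)$-tuples $\Sigma$ of distinct entries of $B$. We first show that
\begin{equation}\label{eq:U}
\Prob(U<\sigma/2)\ll k^{-4}.
\end{equation}
Extend $\psi-\sigma$ by zero to $[n]^{d+1}$, and take its Hoeffding decomposition \cite{hoeffding48}. This decomposition is orthogonal and equivariant, and every component has $A_n$-average zero. By \eqref{eq:poincare}, the components involving at most $k$ coordinates have total squared norm $O(\cE(\Phi)/\gamma_k)$. Every other component involves at least $k-1$ coordinates of $\Sigma$.

When the entries of $(B,x,y)$ are independent, averaging over $\Sigma$ keeps the parts of different degrees in $\Sigma$ orthogonal, and multiplies the squared norm of the part of degree $i$ by at most $\binom{d-1}i/\binom{l-3}i$. For $i\ge k-1$ this factor is at most $e^{-v/5}$. Independent entries are distinct with probability $1-o(1)$, so
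\[
\E(U-\sigma)^2\ll\cE(\Phi)/\gamma_k+e^{-v/5}\ll\sigma^2k^{-4},
\]
and \eqref{eq:U} follows.

For $\bx,\by\in\Omega_l$, define
\[
\mathcal K(\bx,\by)=\exp\Big(-\frac{k^4}\sigma\,\E_J\|\Phi(\bx_J)-\Phi(\by_J)\|^2\Big),
\]
where $J$ ranges over the injections $[d]\to[l]$. This Gaussian kernel is positive definite, so $\mathcal K(\bx,\by)=\langle\Theta(\bx),\Theta(\by)\rangle$ for some map $\Theta$ from $\Omega_l$ to the unit sphere of a Hilbert space. Given a $3$-cycle $\tau\in S_l$, a proportion at least $l^{-3}$ of the injections $J$ end at a specified position moved by $\tau$ and avoid the other two. It therefore follows from \eqref{eq:U} that
\begin{equation}\label{eq:far.apart}
\E\,\mathcal K(\bx,\bx\tau)\ll k^{-4}+e^{-k/128}\ll k^{-4}.
\end{equation}
On the other hand,
\begin{equation}\label{eq:slow}
\E[1-\mathcal K(\bx,X_t\bx)]\le2k^4t\cE(\Phi)/\sigma\le1/10.
\end{equation}

Suppose now that $\Omega_{l-j}$ is mixed at time $t$. Let $p(\bx,\by)$ be the density at $\by$ of $X_t\bx$ with respect to the uniform measure on $\Omega_l$. It is at most $n^j$ times the corresponding density for the first $l-j$ coordinates. The pairs at which the latter exceeds $2$ carry mass at most $1/5$. The truncated kernel $p'=p1_{\{p\le2n^j\}}$ therefore has mean at least $4/5$. If $W$ is the operator with this kernel, \eqref{eq:slow} gives $\langle W\Theta,\Theta\rangle\ge7/10$.

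The operator $W$ is self-adjoint and commutes with $S_l$, and it satisfies $\|W\|\le1$ and $\|W\|_{\rm HS}^2\le2n^j$. On the isotypic component of a character $\chi$, each eigenvalue has multiplicity at least $\chi(1)$. So $W$ has norm at most $1/10$ on that component if $\chi(1)>200n^j$. At least $3/5$ of the squared norm of $\Theta$ therefore lies in components with $\chi(1)\le200n^j\le l^{l/10}$.

The average of all $3$-cycles acts on each component as the scalar $\chi(c_3)/\chi(1)$. Lemma \ref{lem:cycles}, with $s=2$ and $q=l^{1/10}$, now gives
\[
\E_\tau\E\,\mathcal K(\bx,\bx\tau)\ge\tfrac35C^{-4}l^{-2/5}-\frac1{l-2},
\]
contradicting \eqref{eq:far.apart}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:middle}]
Let $v=\lceil80\log k\rceil$, noting that $2v\le j\le k/2$. We claim that if $k\le m\le5k/2$ and $\Omega_m$ is mixed at a time $t\ge1/\gamma_k$, then $\Omega_d$ is mixed at time $k^{20}t$, where $d=m+j-v$.

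Suppose not. Let $p_u$ be the symmetric transition density on $\Omega_d$ at time $u$, and consider the unit vectors $\Phi_u(\bx)=\sqrt{p_u(\bx,\cdot)}\in L^2(\Omega_d)$. The inequality $4(\sqrt a-\sqrt b)^2\le(a-b)(\log a-\log b)$ gives
\[
4\cE(\Phi_u)\le-\frac{\partial}{\partial u}\,\E\,p_u\log p_u.
\]
The entropy on the right lies between $0$ and $d\log n$, so there is some $u\le k^{20}t$ with $\cE(\Phi_u)\le k^{-17}/t$. A probability density $p$ at total variation distance $\delta$ from uniform satisfies $(\E\sqrt p)^2\le1-\delta^2$. Since $\Omega_d$ is not mixed at time $u$, it follows that $\|\E\Phi_u\|^2\le99/100$.

Two random disjoint tuples $\bx,\by$ therefore satisfy $\E\|\Phi_u(\bx)-\Phi_u(\by)\|^2\gg1$. Pass from $\bx$ to $\by$ one coordinate at a time. After reordering the coordinates, we find that the quantity $\sigma$ of Lemma \ref{lem:not.mixed} is $\gg d^{-2}$, and so is at least $k^{-3}$. That lemma now says that $\Omega_m$ is not mixed at time $t$. This contradiction proves the claim.

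The set $\Omega_k$ is mixed at time $n/\gamma_k$. After $O(k/j)=O(\log n/\log k)$ applications of the claim, we find that $\Omega_{\lceil5k/2\rceil}$ is mixed at a time $t$ with $1/\gamma_k\le t\le n^{O(1)}/\gamma_k$.

Finally, let $f\in L^2_0(\Omega_{2k})$ be a unit vector with $\cE(f)=\gamma_{2k}$. Apply Lemma \ref{lem:marginals} and set $\phi_i=\min\{h_{[i]},1\}$, so that $\cE(\phi_i)\le2\gamma_{2k}$. Since $\phi_0=1$ and $\E\phi_{2k}\le1/2$, there is some $i$ with $\E\phi_i-\E\phi_{i+1}\ge1/(4k)$. For each $\Sigma\in\Omega_i$, at least one point $x$ satisfies $\phi_{i+1}(\Sigma,x)\ge\phi_i(\Sigma)$. Hence
\[
\E|\phi_{i+1}(\Sigma,x)-\phi_{i+1}(\Sigma,y)|\ge\frac1{4kn}.
\]
View $\phi_{i+1}$ as a function on $\Omega_{2k}$, with the $(i+1)$th coordinate moved to the end. It then has $\sigma\ge n^{-4}$. Lemma \ref{lem:not.mixed}, with $d=2k$ and $v=\lfloor k/2\rfloor$, forces $2\gamma_{2k}>n^{-8}/(k^5t)$, as required.
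\end{proof}

\section{Long tuples}\label{sec:long}

In this section we complete the proof of Theorem \ref{thm:gap}. We can no longer afford a power of $n$ each time $k$ doubles, and so we work with traces in place of gaps. Keep the lean generating set fixed, and let $Z_k(t)$ be the trace of $e^{-tL}$ on $L^2(\Omega_k)$. This is the expected number of tuples in $\Omega_k$ fixed by $X_t$. It is non-increasing in $t$, and
\begin{equation}\label{eq:Z}
1\le Z_k(t)\le Z_{k+1}(t)\le nZ_k(t),\qquad Z_k(mt)-1\le(Z_k(t)-1)^m\quad(m\in\mathbb N).
\end{equation}

\begin{prop}\label{prop:long}
There is an absolute constant $\theta>0$ with the following property. Let $\log^{20}n\le k\le2n/5$, let $k'=k+\lfloor\theta k\rfloor$, and suppose that $Z_k(t)\le1+2^{-k}$. Then $Z_{k'}(t')\le1+2^{-k'}$ for some $t'$ with
\[
\log(t'/t)\ll\frac{\log n}{\log k}+\log\log n.
\]
\end{prop}

Write $a=\lfloor\theta k\rfloor$, where $\theta\le1/24$ will be chosen below. The next lemma rests on the fact that a cycle of a permutation is determined by any one of its points.

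\begin{lemma}\label{lem:halve}
There is an absolute constant $C_0\ge1$, independent of $\theta$, such that the following holds. Let $k$ be as in Proposition \ref{prop:long}, and let $k\le d\le k+2a$. Suppose that $Z_k(t)\le2$ and that $\log Z_d(t)\le\Delta\le\frac1{20}k\log k$. Then
\[
\log Z_d(2t)\le C_0a+\Delta/2.
\]
\end{lemma}
\begin{proof}
Set $q=e^{2\Delta/k}\le k^{1/10}$ and $s=2\lceil\log n\rceil$, and let $k<l\le d$. For an irreducible character $\chi$ of $S_l$, let $y_\chi(t)\ge0$ be the trace of $e^{-tL}$ on its multiplicity space in $L^2(\Omega_l)$. Then $Z_l(t)=\sum_\chi\chi(1)y_\chi(t)$ and $y_\chi(2t)\le y_\chi(t)^2$. Hence
\[
\sum_{\chi(1)>q^l}\chi(1)y_\chi(2t)\le q^{-l}Z_l(t)^2\le1.
\]
If $\tau\in S_l$ is an $(s+1)$-cycle, Lemma \ref{lem:cycles} therefore gives
\[
\sum_\chi\chi(\tau)y_\chi(2t)\ge(Cq)^{-2s}(Z_l(2t)-1)-1.
\]

The left-hand side is the expected number of $\bx\in\Omega_l$ with $X_{2t}\bx=\bx\tau$. Such a tuple is determined by $l-s-1$ fixed points of $X_{2t}$ together with one further point. The expectation is thus at most $nZ_{l-s-1}(2t)$, and we obtain
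\[
Z_l(2t)\le3n(Cq)^{2s}Z_{l-s-1}(2t)\le(eCq)^{2s}Z_{l-s-1}(2t).
\]
At most $3a/s$ applications of this inequality take us from $d$ to an index at most $k$. It follows that
\[
\log Z_d(2t)\le\log2+6a\log(eC)+12\theta\Delta.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:long}]
Choose $\theta$ so that $4\theta e^{3C_0}\le1/4$, and let $j=\lfloor k\log k/(100\log n)\rfloor$. Starting from $d=k$, we alternately increase $d$ by at most $j$ and double the time, until $d=k+2a$. This maintains the bound $\log Z_d\le\frac1{50}k\log k$. Indeed, by \eqref{eq:Z} the first operation adds at most $\frac1{100}k\log k$ to $\log Z_d$, and by Lemma \ref{lem:halve} the second restores the bound. The number of doublings is $O(\log n/\log k)$. After $O(\log\log n)$ further applications of Lemma \ref{lem:halve}, we reach a time $u\ge3t$ at which
\[
Z_d(u)\le e^{3C_0a},\qquad d=k+2a\le n/2.
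\]

We now give up $a$ coordinates in order to bring the trace close to $1$. Let $l\le n/2$ and let $\lambda$ be a partition of $i\le l$, with $f^\lambda$ standard tableaux. By Young's rule \cite{jk}, the representation of $S_n$ indexed by $(n-i,\lambda)$ occurs in $L^2(\Omega_l)$ with multiplicity $\binom lif^\lambda$, and no other representations occur. There are therefore numbers $z_i\ge0$, independent of $l$, such that
\[
Z_l(u)=1+\sum_{i=1}^l\binom liz_i\qquad(l\le n/2).
\]
For $k<i\le k'$ we have
\[
\binom{k'}i\Big/\binom di=\binom{d-i}a\Big/\binom da\le(4\theta)^a.
\]
Treating the ranges $i\le k$ and $i>k$ separately, and using \eqref{eq:Z}, we deduce that
\[
Z_{k'}(u)-1\le2^{k'}(Z_k(u)-1)+(4\theta)^aZ_d(u)\le2^{k'-3k}+4^{-a}\le2^{-a}.
\]
By \eqref{eq:Z} again, we may take $t'=\lceil k'/a\rceil u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Proposition \ref{prop:short}, followed by $O(\log\log n)$ applications of Proposition \ref{prop:middle}, gives an integer $k_0$ between $\log^{20}n$ and $2\log^{20}n$ with $\gamma_{k_0}\ge n^{-O(\log\log n)}$. At time $t_0=n/\gamma_{k_0}$ we have $Z_{k_0}(t_0)-1\le n^{k_0}e^{-n}\le2^{-k_0}$.

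Apply Proposition \ref{prop:long} repeatedly to obtain pairs $(k_i,t_i)$, stopping at the first index $m$ with $k_m>2n/5$. Since $\log k_i\gg i+1$, we have $m\ll\log n$ and
\[
\log(t_m/t_0)\ll\sum_{i<m}\Big(\frac{\log n}{i+1}+\log\log n\Big)\ll\log n\log\log n.
\]
Finally, $\exp(-t_m\gamma_{k_m})\le Z_{k_m}(t_m)-1\le2^{-k_m}$, so that
\[
\gamma_{\lceil2n/5\rceil}\ge\gamma_{k_m}\ge1/t_m\ge n^{-O(\log\log n)}.\qedhere
\]
\end{proof}

\end{document}
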